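\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Bs}{\mathbf{B}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Symmetric divisors on $\overline{M}_{0,n}$ with prescribed base loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mori dream space, Stable rational curve, Hyperelliptic curve, Stable map, Residue}

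\begin{document}
\maketitle

\section*{Abstract}
We prove that the moduli space $\Mb_{0,n}/\Sym_n$ of stable rational curves with $n$ unordered marked points is not a Mori dream space for $n\geq77$. The same holds for the moduli space of stable hyperelliptic curves of genus $g\geq38$, and for the Kontsevich spaces of rational curves of degree $d\geq77$ in any projective space. We also show that, for $n>2^m$, every complete linear system on $\Mb_{0,m}$ is the restriction of a symmetric one on $\Mb_{0,n}$. It follows that, for large $n$, some big divisor on $\Mb_{0,n}/\Sym_n$ has a section ring which is not finitely generated.

\section*{Résumé}
L'espace des modules $\Mb_{0,n}/\Sym_n$ des courbes rationnelles stables à $n$ points non ordonnés n'est pas un espace de rêve de Mori pour $n\geq77$. Il en va de même des espaces de courbes hyperelliptiques stables de genre $g\geq38$ et des espaces de Kontsevich en degré $d\geq77$. De plus, pour $n>2^m$, tout système linéaire complet sur $\Mb_{0,m}$ est la restriction d'un système symétrique sur $\Mb_{0,n}$.

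\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Mb_{0,n}$ be the moduli space of stable rational curves with $n$ marked points, and let $\Mt_n=\Mb_{0,n}/\Sym_n$ be its quotient by the permutations of these points. A normal $\QQ$-factorial projective variety with finitely generated Picard group is a \emph{Mori dream space} if its Cox ring is finitely generated. On such a variety every effective divisor has a projective model, and only finitely many models occur.

Hu and Keel \cite{HK00} asked whether $\Mb_{0,n}$ is a Mori dream space. It is one for $n\leq6$. A negative answer was given for $n\geq134$ in \cite{CT15}, for $n\geq13$ in \cite{GK16}, for $n\geq10$ in \cite{HKL18}, for $n\geq8$ in \cite{Mul25} and finally for $n=7$ in \cite{Bra26}. The last two papers, like \cite{CLTU23}, show that the pseudoeffective cone is not polyhedral.

These results do not pass to the quotient. The Picard number of $\Mt_n$ is only $\lfloor n/2\rfloor-1$, and Keel and McKernan \cite{KM13} proved that its effective cone is simplicial for every $n$. All the models of $\Mt_6$ and of $\Mt_7$ were found by Moon \cite{Moo15,Moo17}. This leaves the symmetric form of the question of Hu and Keel.

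\begin{center}
\emph{Is the moduli space of stable rational curves with $n$ unordered marked points\\ a Mori dream space for every $n$?}
\end{center}

To our knowledge, no value of $n$ was known for which this fails. We show that it fails for all $n\geq77$.

The question also concerns other moduli spaces. The space of stable hyperelliptic curves of genus $g$ is isomorphic to $\Mt_{2g+2}$ (see \cite{AL02}). For hyperelliptic curves, non-polyhedral effective cones were obtained in \cite{BM21} after marking at least two points. The symmetric divisors also govern the ample cone of the Kontsevich spaces \cite{CHS09}, whose models have been described in low degree, for instance in \cite{Che08}.

\subsection{Definitions.}
Let $X$ be a normal projective variety. The \emph{stable base locus} $\Bs(L)$ of a class $L\in\Pic(X)_\QQ$ is the common zero set of the sections of the sufficiently divisible multiples of $L$. The \emph{cone of free classes} at a point $x\in X$ is the convex cone
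\begin{equation}
\Fr(X,x):=\{L\in\Pic(X)_\QQ : x\notin\Bs(L)\}.
\end{equation}
On a Mori dream space all these cones are finitely generated (see Lemma~\ref{lem:free}).

A class on $\Mb_{0,n}$ is \emph{symmetric} if it is invariant under $\Sym_n$. Pullback identifies $\Pic(\Mt_n)_\QQ$ with the space of symmetric classes.

\subsection{Unordered points, covers and stable maps.}
Our main result is the following.

\begin{thm}\label{thm:main}
For every $n\geq77$, there is a point $x\in\Mt_n$ such that the cone $\Fr(\Mt_n,x)$ is not finitely generated. In particular, $\Mt_n$ is not a Mori dream space.
\end{thm}

The bound is not optimal: the proof also applies to some smaller values, such as $n=62$. We do not determine the smallest $n$ for which $\Mt_n$ fails to be a Mori dream space.

Every variety which maps onto $\Mt_n$ inherits the conclusion.

\begin{cor}\label{cor:covers}
The following varieties are not Mori dream spaces:
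\begin{enumerate}[i)]
\item the quotient of $\Mb_{0,n}$ by any subgroup of $\Sym_n$, for $n\geq77$;
\item the moduli space of stable hyperelliptic curves of genus $g\geq38$;
\item the normalized Hurwitz space of simply branched admissible covers of the line of degree $d\geq2$ and genus $g$, with unordered branch points, for $g+d\geq40$.
\end{enumerate}
\end{cor}

For spaces of stable maps we use instead a rational retraction onto $\Mt_d$.

\begin{thm}\label{thm:kontsevich}
For $r\geq1$, $s\geq0$ and $d\geq77$, the Kontsevich space $\Mb_{0,s}(\PP^r,d)$ is not a Mori dream space.
\end{thm}

\subsection{Prescribed linear systems.}
When $n$ is larger, symmetric divisors reproduce every linear system on a given $\Mb_{0,m}$.

\begin{thm}\label{thm:prescribed}
Let $m\geq4$ and $n>2^m$. There is an embedding $\iota\colon\Mb_{0,m}\to\Mb_{0,n}$ with the following property. Every line bundle $L$ on $\Mb_{0,m}$ is the restriction of a symmetric line bundle $B$ such that
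$$\iota^*\colon H^0(\Mb_{0,n},kB)\longrightarrow H^0(\Mb_{0,m},kL)$$
is surjective for all $k\geq0$.
\end{thm}

Combined with results of \cite{Bra26} and \cite{GK16}, this has two consequences.

\begin{cor}\label{cor:models}
\begin{enumerate}[i)]
\item For $n\geq129$, the divisors of $\Mt_n$ have infinitely many distinct stable base loci.
\item For all sufficiently large $n$, there is a big divisor on $\Mt_n$ whose section ring is not finitely generated.
\end{enumerate}
\end{cor}

The closest earlier result is due to Fedorchuk and Mellit \cite{FM25}. They realize F-nef classes as pullbacks of symmetric F-nef classes by attaching maps, and deduce that the symmetric and non-symmetric F-conjectures are equivalent. We use the same kind of maps, but we extend sections, and our classes need not be nef.

\subsection{Organization of the article.}
Our argument resembles the method by which Gendron and Tahar \cite{GT22} construct $k$-differentials with prescribed residues. They first treat configurations with few singularities. They then break up these singularities without changing the residues. The special cases are governed by resonances, that is, by linear relations between partial sums.

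Our small configuration has eight points. Prescribing the ratio of the $k$-residues of three $k$-differentials cuts out a surface in $\Mb_{0,8}$. This surface carries a nef class which is not semiample, by the mechanism of Zariski's example \cite{Zar62}. Elliptic curves on blown-up toric surfaces were already used in the study of $\Mb_{0,n}$ in \cite{CLTU23}, and isoresidual fibrations in \cite{Mul25}.

We then break up each marked point into several points, the number of which is its weight. This can be done without changing the sections of the divisor under consideration. The new divisor can be made symmetric unless a resonance between partial sums of the weights prevents it. The bound $77$ comes from a choice of weights for which the remaining resonances are harmless.

Section~\ref{sec:toolbox} introduces the operation of breaking up marked points. Section~\ref{sec:surface} studies the isoresidual surface. Section~\ref{sec:resonant} proves Theorem~\ref{thm:main}, Corollary~\ref{cor:covers} and Theorem~\ref{thm:kontsevich}, without using the known negative results on $\Mb_{0,n}$. Section~\ref{sec:nonresonant} proves Theorem~\ref{thm:prescribed} and Corollary~\ref{cor:models}.

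\subsection{Conventions.}
We work over $\CC$, and all moduli spaces are coarse. Classes of divisors have rational coefficients unless stated otherwise. For a finite set $P$ with at least four elements, $\Mb_P$ is the moduli space of stable rational curves marked by $P$.

A \emph{split} of $P$ is an unordered partition of $P$ into two nonempty parts. We designate it by either of its parts. A split is \emph{proper} if both parts have at least two elements. The boundary divisor associated with a proper split $J$ is $D_J$, and sums of boundary divisors always run over proper splits.

\section{Toolbox}\label{sec:toolbox}

We recall the standard relations between divisors in Section~\ref{sec:div} and give three properties of the cones of free classes in Section~\ref{sec:free}. Section~\ref{sec:break} contains the basic construction, and Section~\ref{sec:res} defines resonances.

\subsection{Boundary divisors and $\psi$-classes}\label{sec:div}
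The facts below can be found in \cite{Kee92,Kap93,AC98}. The group $\Pic(\Mb_P)$ is free and is generated by the $D_J$. For distinct $p,q,r\in P$ we have
\begin{equation}\label{eq:psi}
\psi_p=\sum_{\substack{p\in J\\ q,r\notin J}}D_J,\qquad
\psi_p+\psi_q=\sum_{\substack{p\in J\\ q\notin J}}D_J,\qquad
K_{\Mb_P}=\sum_{p\in P}\psi_p-2\sum_J D_J .
\end{equation}
If $P\subset P'$ and $\rho\colon\Mb_{P'}\to\Mb_P$ is the forgetful morphism, then
\begin{equation}\label{eq:forget}
\rho^*D_J=\sum_{I\cap P=J}D_I,\qquad \rho^*\psi_p=\psi_p-\sum_{I\cap P=\{p\}}D_I .
\end{equation}

Suppose that two elements of $P$ are named $0$ and $\infty$. On a smooth curve, place them at $0$ and $\infty$, and let $z_p$ be the positions of the other points. The maps $(z_p)_p$ and $(z_p^{-1})_p$ extend to morphisms $\Mb_P\to\PP^{|P|-3}$, called \emph{Kapranov morphisms}. They pull back the hyperplane class to $\psi_\infty$ and $\psi_0$ respectively.

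The \emph{type} of a split $I$ of $\{1,\dots,n\}$ is $t(I)=\min(|I|,n-|I|)$. By averaging over $\Sym_n$, the symmetric classes on $\Mb_{0,n}$ are exactly the classes
$$B_\ell:=\sum_I\ell(t(I))\,D_I,\qquad \ell\colon\{2,\dots,\lfloor n/2\rfloor\}\to\QQ .$$
The class $\psi=\psi_1+\dots+\psi_n$ is symmetric and big.

\subsection{Cones of free classes}\label{sec:free}

\begin{lem}\label{lem:free}
Let $X$ be a normal $\QQ$-factorial projective variety.
\begin{enumerate}[i)]
\item If $X$ is a Mori dream space, then $\Fr(X,x)$ is finitely generated for every $x\in X$.
\item If $q\colon X\to X/G$ is the quotient by a finite group, then $\Bs(q^*L)=q^{-1}(\Bs(L))$ for every class $L$ on $X/G$.
\item Let $h\colon X\dashrightarrow Y$ be a rational map to a normal projective variety. Let $\sigma\colon Y\to X$ be a morphism with image in the domain of $h$, such that $h\circ\sigma=\mathrm{id}$. Then $\sigma^*\Fr(X,\sigma(y))=\Fr(Y,y)$ for every $y\in Y$.
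\end{enumerate}
\end{lem}

\begin{proof}
For i), choose line bundles $L_1,\dots,L_r$ forming a basis of $\Pic(X)_\QQ$. The ring $\bigoplus_{a\in\ZZ^r}H^0(X,\sum a_iL_i)$ has finitely many homogeneous generators. If a section does not vanish at $x$, then some monomial in the generators has the same degree and does not vanish at $x$. So $\Fr(X,x)$ is spanned by the degrees of the generators which do not vanish at $x$.

For ii), the inclusion $\Bs(q^*L)\subset q^{-1}(\Bs(L))$ is clear. Let $x\notin\Bs(q^*L)$. This locus is $G$-invariant, so a general section of a suitable multiple of $q^*L$ vanishes at no point of the orbit of $x$. The product of its translates descends to $X/G$ and does not vanish at $q(x)$.

For iii), restricting sections along $\sigma$ gives one inclusion. For the other, let $s$ be a section of a line bundle $L$ on $Y$ with $s(y)\neq0$. The complement of the domain of $h$ has codimension at least two. Since $X$ is normal and $\QQ$-factorial, a power of $h^*L$ extends to a line bundle on $X$, and the same power of $h^*s$ extends to a section of it. This section does not vanish at $\sigma(y)$, and the line bundle restricts along $\sigma$ to a power of $L$.
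\end{proof}

\subsection{Breaking up marked points}\label{sec:break}
A \emph{system of weights} on $P$ is a family of integers $w_p\geq2$. Let $n$ be their sum, and write $w(J)=\sum_{p\in J}w_p$. The \emph{type} of a split $J$ of $P$, proper or not, is
$$t(J)=\min\bigl(w(J),\,n-w(J)\bigr).$$

Partition $\{1,\dots,n\}$ into \emph{clusters} $X_p$ of cardinality $w_p$. Choose one element in each cluster, so that $P$ becomes a subset of $\{1,\dots,n\}$. For each $p$, fix a smooth rational curve marked by $X_p$ and by one more point. Gluing these curves at the marked points defines a morphism
$$\iota\colon\Mb_P\to\Mb_{0,n}.$$
It is a section of the forgetful morphism $\rho\colon\Mb_{0,n}\to\Mb_P$, hence a closed embedding. To each function $\ell$ we associate the following class on $\Mb_P$:
\begin{equation}\label{eq:L}
L_\ell:=\sum_J\ell(t(J))\,D_J-\sum_{p\in P}\ell(t(\{p\}))\,\psi_p .
\end{equation}

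\begin{prop}[Breaking up the marked points]\label{prop:break}
We have $\iota^*B_\ell=L_\ell$ and $\iota^*\psi=0$. If $N$ is a sufficiently large and divisible integer, the symmetric class $B=B_\ell+N\psi$ satisfies
$$B=\rho^*L_\ell+F,$$
where $F$ is an effective divisor disjoint from $\iota(\Mb_P)$. If $\ell$ takes integer values, this is an equality of integral classes. In particular,
$$\iota^{-1}(\Bs(B))=\Bs(L_\ell).$$
\end{prop}

\begin{proof}
Call a divisor $D_I$ of $\Mb_{0,n}$ \emph{remote} if $I$ is not a union of clusters. Every node of a curve in the image of $\iota$ separates the marked points into two unions of clusters. So the remote divisors are disjoint from $\iota(\Mb_P)$. We write $\equiv$ for equality modulo integral combinations of remote divisors.

Let $J$ be a proper split of $P$ and let $X_J=\bigcup_{p\in J}X_p$. The first formula of \eqref{eq:forget} gives $\rho^*D_J\equiv D_{X_J}$. Next, apply the first formula of \eqref{eq:psi} on $\Mb_{0,n}$ with $q\in X_p\setminus\{p\}$, which is possible because $w_p\geq2$. It gives $\psi_p\equiv0$. By \eqref{eq:forget} we deduce $\rho^*\psi_p\equiv-D_{X_p}$. The divisors $D_{X_J}$ and $D_{X_p}$ are all the boundary divisors which are not remote, so
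\begin{equation}\label{eq:congr}
B_\ell-\rho^*L_\ell\ \text{ is a combination of remote divisors.}
\end{equation}
Its coefficients are integers if $\ell$ takes integer values.

Now add up the second formula of \eqref{eq:psi} over all pairs of elements of $X_p$, divide by $w_p-1$ and sum over $p$. We obtain
\begin{equation}\label{eq:cut}
\psi=\sum_I\left(\sum_{p\in P}\frac{|I\cap X_p|\cdot|X_p\setminus I|}{w_p-1}\right)D_I .
\end{equation}
The coefficient of $D_I$ is positive if $D_I$ is remote and is zero otherwise. Together with \eqref{eq:congr} and $\rho\circ\iota=\mathrm{id}$, this proves all the assertions except the last one.

Finally, a section of $kB$ restricts to a section of $kL_\ell$. Conversely, let $s$ be a section of $kL_\ell$. The product of $\rho^*s$ with an equation of $kF$ is a section of $kB$, and it restricts to a nonzero constant multiple of $s$. This gives the equality of the stable base loci.
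\end{proof}

Geometrically, $\iota(\Mb_P)$ is contracted to a point by the morphism associated with $\psi$, which was studied by Boggi \cite{Bog99}.

\subsection{Resonances}\label{sec:res}

\begin{defn}
A \emph{resonance} of a system of weights is a pair of distinct splits of $P$ which have the same type.
\end{defn}

In \eqref{eq:L}, the values of $\ell$ on two splits can be chosen independently unless these splits form a resonance. Resonances are therefore the only restriction on the classes to which Proposition~\ref{prop:break} applies.

\section{An isoresidual surface with eight marked points}\label{sec:surface}

In this section $P=\{0,\infty,p_1,q_1,p_2,q_2,p_3,q_3\}$, and the sets $\{p_j,q_j\}$ are called the \emph{pairs}. We describe a surface $S\subset\Mb_P$ and exhibit a nef class on it which has stable base points. We then explain how to move base loci away from $S$ for classes which are ample on $S$.

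\subsection{The residual map}
Given a smooth curve marked by $P$ and an integer $k\geq3$, consider the $k$-differentials
$$\xi_j=\frac{z-z_{p_j}}{z-z_{q_j}}\left(\frac{dz}{z}\right)^k,\qquad j=1,2,3 .$$
They belong to the stratum $\Omega^k\mathcal{M}_0(1,-1;-k,-k)$. The $k$-residues of $\xi_j$ at $0$ and $\infty$ are $\pi_j=z_{p_j}/z_{q_j}$ and $(-1)^k$. The function $\pi_j$ extends to the forgetful morphism onto $\Mb_{\{0,\infty,p_j,q_j\}}=\PP^1$. This defines a surjective morphism
$$\pi=(\pi_1,\pi_2,\pi_3)\colon\Mb_P\to(\PP^1)^3 .$$

The value $\pi_j=1$ is the forbidden configuration of $k$-residues of \cite[Théorème~1.6(1)]{GT22}. Its fibre lies in the boundary:
\begin{equation}\label{eq:forbidden}
\pi_j^*(1)=\sum_{\substack{p_j,q_j\in J\\ 0,\infty\notin J}}D_J .
\end{equation}
A split which occurs in one of these three sums is a \emph{collision split}.

A proper split is \emph{horizontal} if it cuts none of the sets $\{0,\infty,p_j,q_j\}$ into two parts with two elements. The horizontal splits are given by:
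\begin{enumerate}[(a)]
\item the $12$ sets formed by two points from two different pairs;
\item the $8$ sets formed by one point from each pair;
\item the $6$ sets formed by $0$ and by one or two whole pairs.
\end{enumerate}

For a general $\alpha\in(\CC^*)^3$, let $S=\pi^{-1}(\alpha_1^2,\alpha_2^2,\alpha_3^2)$. If $J$ is not horizontal, then some $\pi_j$ maps $D_J$ to $0$, $1$ or $\infty$. In that case $D_J$ is disjoint from $S$.

Let $Y$ be the blow-up of $\PP^2$ at the three coordinate points. It is the graph of the involution $\tau\colon(x_1:x_2:x_3)\mapsto(x_1^{-1}:x_2^{-1}:x_3^{-1})$, which therefore acts on $Y$. We denote by $H$ the pullback of the class of a line and set $H'=\tau^*H$. We keep these names on blow-ups of $Y$.

\begin{lem}\label{lem:surface}
For general $\alpha$, the fibre $S$ is the blow-up of $Y$ at the eight points $(\alpha_1^{\pm1}:\alpha_2^{\pm1}:\alpha_3^{\pm1})$. The restrictions of $\psi_\infty$ and of $K_{\Mb_P}$ to $S$ are $H$ and $K_S$.
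\end{lem}

\begin{proof}
Apply generic smoothness to $\pi$ and to its restrictions to the closed boundary strata. The fibre $S$ is smooth of pure dimension two, with trivial normal bundle, so $K_S=K_{\Mb_P}|_S$. It meets each boundary divisor in a smooth curve, possibly empty, and each stratum of codimension two in a finite set. In particular, the locus $S^\circ\subset S$ of smooth curves is dense.

On $S^\circ$ we write $z_{p_j}=\alpha_jx_j$ and $z_{q_j}=\alpha_j^{-1}x_j$. The point $(x_1:x_2:x_3)$ identifies $S^\circ$ with the complement in $Y$ of $18$ irreducible curves. These are the six toric boundary curves and the twelve curves $x_i/x_j=\alpha_i^{\pm1}\alpha_j^{\pm1}$. Hence $S$ is irreducible. The two Kapranov morphisms show that $(x_1:x_2:x_3)$ and its image by $\tau$ both extend to morphisms $S\to\PP^2$. We get a birational morphism $S\to Y$, and $\psi_\infty|_S=H$.

For each horizontal split $J$, the curve $D_J\cap S$ is irreducible. It suffices to check this on the open stratum of $D_J$. In case (a), the intersection is an open subset of one of the twelve curves above. In case (b), the component containing $0$ and $\infty$ is determined by $\alpha$ and the other component is arbitrary, so the intersection is $M_{0,4}$. In case (c), the component which carries one pair is determined by $\alpha$. The other component depends on one ratio $x_i/x_j$, which varies in an open subset of $\CC^*$.

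So $S\setminus S^\circ$ has $26$ irreducible components, while $Y\setminus S^\circ$ has $18$. It follows that $S\to Y$ contracts exactly eight curves. The eight curves of case (b) are mapped to the eight distinct points of the statement. Therefore $S\to Y$ is the blow-up of these points.
\end{proof}

\subsection{Obstruction}
For $c=(c_1:c_2:c_3)\in\PP^2$, consider the plane cubic
\begin{equation}\label{eq:cubic}
\det\begin{pmatrix}1&c_1x_1&x_1^2\\ 1&c_2x_2&x_2^2\\ 1&c_3x_3&x_3^2\end{pmatrix}
=c_1x_1(x_2^2-x_3^2)+c_2x_2(x_3^2-x_1^2)+c_3x_3(x_1^2-x_2^2)=0 .
\end{equation}
It passes through the coordinate points, so it defines an anticanonical curve $C_c$ of $Y$.

\begin{lem}\label{lem:torsion}
For very general $c$, the curve $C_c$ is smooth and irreducible, and the restriction of $H-H'$ to $C_c$ is not torsion.
\end{lem}

\begin{proof}
The base points of the net \eqref{eq:cubic} are the coordinate points and the four points $(1:\pm1:\pm1)$. At each of them, one of the three generators of the net is smooth. By Bertini's theorem the general cubic is smooth, and it is then isomorphic to $C_c$.

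The curves $C_c$ form a flat family. By semicontinuity, it is enough to find one value of $c$ such that $H^0(C_c,N(H-H'))=0$ for all $N\geq1$. We take $c=(4:4:5)$. In the chart $x_3=1$, equation \eqref{eq:cubic} becomes
$$(x_1-x_2)\bigl(5x_1+5x_2-4x_1x_2-4\bigr)=0 .$$
This cubic is smooth at the coordinate points. So $C_c$ is the union of a line and a smooth conic, which meet at the points $(2,2)$ and $(\tfrac12,\tfrac12)$.

Trivialize $H$ and $H'$ over the torus in such a way that they are globally generated by the spaces of sections
$$W=\langle x_1,x_2,1\rangle\qquad\text{and}\qquad W'=\langle x_1^{-1},x_2^{-1},1\rangle .$$
On the line we have $x_1W'=W$. On the conic we have $x_1x_2W'=W$, because $4x_1x_2=5x_1+5x_2-4$. Hence $H-H'$ is trivial on each component, with generator $x_1$ on the line and $x_1x_2$ on the conic.

A section of $N(H-H')$ is thus equal to $ax_1^N$ on the line and to $b(x_1x_2)^N$ on the conic, for some constants $a$ and $b$. These expressions must agree at the two nodes. This gives $a=2^Nb$ and $a=2^{-N}b$, so $a=b=0$.
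\end{proof}

From now on, $\alpha$ is fixed and very general.

\begin{prop}\label{prop:obstruction}
The class $D=2H-3K_S$ is nef on $S$, and $\Bs(D)$ is not empty.
\end{prop}

\begin{proof}
Let $c_j=\alpha_j+\alpha_j^{-1}$, so that $c$ satisfies the conclusion of Lemma~\ref{lem:torsion}. The roots of the polynomial $z^2-c_jx_jz+x_j^2$ are $\alpha_j^{\pm1}x_j$. At each of the eight points of Lemma~\ref{lem:surface}, these three polynomials have a common root. They are then linearly dependent, and the determinant \eqref{eq:cubic} vanishes.

The smooth curve $C_c$ thus passes through the eight points. Its strict transform $C\subset S$ has class $-K_S$, and
$$C^2=6-8=-2,\qquad H\cdot C=3 .$$
So $D=2H+3C$ has degree zero on $C$. It has nonnegative degree on every other irreducible curve, hence it is nef.

The involution $\tau$ permutes the eight points and lifts to $S$. It preserves $C$, which is the only effective divisor in the class $-K_S$. If $D|_C$ were torsion, then
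$$(D-\tau^*D)|_C=2(H-H')|_C$$
would be torsion too, contradicting Lemma~\ref{lem:torsion}. So $D|_C$ has degree zero and is not torsion. No positive multiple of it has a nonzero section, and therefore $C\subset\Bs(D)$.
\end{proof}

The curve $C$ is the trace on $S$ of the Keel--Vermeire divisor \cite{Ver02} associated with the three pairs.

\subsection{Construction}

\begin{lem}\label{lem:construction}
Let $V$ be a reduced effective divisor on $\Mb_P$ which is disjoint from $S$ and contains $D_J$ for every collision split $J$. Let $L$ be a class on $\Mb_P$ whose restriction to $S$ is ample. Then $\Bs(L+NV)$ is disjoint from $S$ for some rational number $N\geq0$.
\end{lem}

\begin{proof}
Since $L$ is ample on the fibre $S$, it is relatively ample over a neighbourhood of the point $\pi(S)$ (see \cite[Theorems~1.2.17 and~1.7.8]{Laz04}). So there is an integer $e\geq1$ such that $\pi^*\pi_*\mathcal{O}(eL)\to\mathcal{O}(eL)$ is surjective along $S$. The sheaf $\pi_*\mathcal{O}(eL)\otimes\mathcal{O}(a,a,a)$ is globally generated for a large integer $a$. Setting $A=\sum_j\pi_j^*(1)$, we find that $eL+aA$ has no base point on $S$.

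By \eqref{eq:forbidden}, the divisor $3V-A$ is effective and supported on $V$. So $eL+3aV$ has no base point on $S$ either, and we take $N=3a/e$.
\end{proof}

\section{Weights with resonances}\label{sec:resonant}

We keep the notation of Section~\ref{sec:surface}. Most boundary divisors of $\Mb_P$ do not meet $S$, so most resonances can be allowed. We first determine weights which avoid the other ones. We then treat $\Mt_n$, and finally the spaces of covers and of stable maps.

\subsection{Admissible weights}

\begin{defn}\label{defn:admissible}
Consider the following four families of splits of $P$:
\begin{enumerate}
\item the split $\{\infty\}$;
\item the splits $\{p\}$ with $p\neq\infty$;
\item the horizontal splits;
\item the collision splits.
\end{enumerate}
A system of weights is \emph{admissible} if there is no resonance between splits of two different families.
\end{defn}

\begin{lem}\label{lem:weights}
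Every integer $n\geq77$ is the sum of an admissible system of weights.
\end{lem}

\begin{proof}
We give weight $2$ to $p_1$ and $q_1$, weight $5$ to $p_2$ and $q_2$, and weight $6$ to $p_3$ and $q_3$. These six weights add up to $26$. The two remaining weights are
$$(w_0,w_\infty)=\begin{cases}(23,\ n-49)&\text{if $n$ is odd,}\\ (23,\ 31)&\text{if $n=80$,}\\ (\frac n2-14,\ \frac n2-12)&\text{if $n$ is even and $n\neq80$.}\end{cases}$$
Let $\Sigma=\{4,10,12,14,16,22\}$. This set is invariant under $s\mapsto26-s$. In all three cases we have
\begin{equation}\label{eq:weights}
w_0,w_\infty\in\{23,25\}\cup\{27,28,\dots\}\qquad\text{and}\qquad|w_\infty-w_0|\notin\Sigma\cup\{0\}.
\end{equation}

\smallskip\noindent\textbf{Splits which do not separate $0$ from $\infty$.}
Since $n>52$, the type of such a split is the weight of the part containing neither $0$ nor $\infty$. In family (2) these types are $2,5,6$. In family (3) they are $7,8,11,13$. In family (4) they are the numbers $2a_1+5a_2+6a_3$ with $0\leq a_j\leq2$ and some $a_j=2$, namely
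$$4,\ 9,\ 10,\ 12,\ 14,\ 15,\ 16,\ 17,\ 18,\ 19,\ 20,\ 21,\ 22,\ 24,\ 26 .$$
These three lists are disjoint.

\smallskip\noindent\textbf{Splits which separate $0$ from $\infty$.}
The weights of the two parts are $w_0+s$ and $w_\infty+26-s$. Here $s=26$ in family (1), $s=0$ in family (2) and $s\in\Sigma$ in family (3). By \eqref{eq:weights}, each of these weights is equal to $23$ or $25$, or is at least $27$. So none of them appears in the three lists above.

It remains to compare two such splits from different families, with parameters $s\neq s'$. They have the same type only if $w_\infty-w_0=s+s'-26$. One of $s$ and $s'$ is equal to $0$ or $26$, so this would give $|w_\infty-w_0|\in\Sigma\cup\{0\}$. This is excluded by \eqref{eq:weights}.
\end{proof}

Some smaller sums are possible. For instance, give weights $2$, $3$ and $16$ to the points of the three pairs, and take $(w_0,w_\infty)=(9,11)$. Then $n=62$, and the four families have the pairwise disjoint sets of types
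$$\{11\},\quad\{2,3,9,16\},\quad\{5,13,15,17,18,19,21\},\quad\{4,6,7,8,10,20,22,23,\dots,28,30\}.$$

\subsection{Unordered points}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take an admissible system of weights with sum $n$, and let $\iota$ be the associated embedding. By Proposition~\ref{prop:obstruction} we can choose a point $y\in\Bs(D)\subset S$. Let $x$ be the image of $\iota(y)$ in $\Mt_n$.

By Lemma~\ref{lem:free}~ii), the cone $\Fr(\Mt_n,x)$ is identified with the cone of symmetric classes $B$ such that $\iota(y)\notin\Bs(B)$. Let $\mathcal{C}\subset\Pic(S)_\QQ$ be its image under the linear map $B\mapsto(\iota^*B)|_S$. A linear image of a finitely generated cone is finitely generated, hence closed. So it suffices to show that $\mathcal{C}$ is not closed in $\Pic(S)_\QQ$.

\smallskip\noindent\textbf{The class $D$ is not in $\mathcal{C}$.}
Restricting sections gives $\mathcal{C}\subset\Fr(S,y)$, and $D\notin\Fr(S,y)$ by the choice of $y$.

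\smallskip\noindent\textbf{The class $D$ is in the closure of $\mathcal{C}$.}
We define three functions $f$, $v$ and $a$ on the set of types.

Let $f$ be equal to $1$ on the type of $\{\infty\}$, to $3$ on the types of family (2), and to $6$ on all other types. By admissibility, $f$ is well defined and takes the value $6$ on the types of the horizontal splits. The other boundary divisors do not meet $S$. Using \eqref{eq:L}, \eqref{eq:psi} and Lemma~\ref{lem:surface}, we get
$$L_f|_S=\Bigl(2\psi_\infty-3\sum_{p\in P}\psi_p+6\sum_JD_J\Bigr)\Big|_S=\bigl(2\psi_\infty-3K_{\Mb_P}\bigr)\big|_S=D .$$

Let $v$ be equal to $1$ on the types of the collision splits and to $0$ elsewhere. By admissibility, $v$ vanishes on the types of families (1), (2) and (3). So $L_v$ is a reduced sum of boundary divisors, none of which is horizontal. It satisfies the hypotheses on $V$ in Lemma~\ref{lem:construction}, and $L_v|_S=0$.

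Finally, let $a$ be such that $B_a$ is ample. Then $L_a=\iota^*B_a$ is ample.

Let $\varepsilon>0$ be rational. Since $D$ is nef, the class $L_{f+\varepsilon a}|_S=D+\varepsilon L_a|_S$ is ample. By Lemma~\ref{lem:construction}, there is a function $\ell=f+\varepsilon a+Nv$ such that $y\notin\Bs(L_\ell)$. Proposition~\ref{prop:break} then gives a symmetric class $B$ with $\iota^*B=L_\ell$ and $\iota(y)\notin\Bs(B)$. Hence
$$D+\varepsilon L_a|_S=L_\ell|_S\in\mathcal{C}.$$
Letting $\varepsilon$ tend to $0$ shows that $\mathcal{C}$ is not closed.

So $\Fr(\Mt_n,x)$ is not finitely generated. By Lemma~\ref{lem:free}~i), $\Mt_n$ is not a Mori dream space.
\end{proof}

\subsection{Covers and stable maps}
We use the following theorem of Okawa \cite[Theorem~1.1]{Oka16}. If $X\to Y$ is a surjective morphism of normal $\QQ$-factorial projective varieties and $X$ is a Mori dream space, then so is $Y$.

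\begin{proof}[Proof of Corollary~\ref{cor:covers}]
The quotients in i) map onto $\Mt_n$. The space in ii) is isomorphic to $\Mt_{2g+2}$ by \cite{AL02}. The branch morphism of \cite{HM82} maps the space in iii) onto $\Mt_{2g+2d-2}$. In each case the number of marked points is at least $77$, so Theorem~\ref{thm:main} and Okawa's theorem apply.
\end{proof}

The two maps of the next proof are those of Coskun, Harris and Starr \cite{CHS09}.

\begin{proof}[Proof of Theorem~\ref{thm:kontsevich}]
The Kontsevich spaces are normal projective varieties with finite quotient singularities \cite{FP97}. Forgetting the marked points is a surjective morphism. By Okawa's theorem, it suffices to treat $X=\Mb_{0,0}(\PP^r,d)$.

Fix a hyperplane $\Pi\subset\PP^r$. On an open subset $U\subset X$, the preimage of $\Pi$ in the source curve consists of $d$ distinct smooth points. Marking these points and stabilizing defines a morphism $h\colon U\to\Mt_d$.

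Fix also a point $o\notin\Pi$ and a line $\Lambda$ through $o$. Given a stable curve with $d$ marked points, map it to $o$ and attach a copy of $(\Lambda,o)$ at each marked point. The result is a stable map of degree $d$ which lies in $U$ and does not depend on the order of the points. This defines a morphism $\sigma\colon\Mt_d\to U$, and $h\circ\sigma=\mathrm{id}$.

Let $x\in\Mt_d$ be the point given by Theorem~\ref{thm:main}. By Lemma~\ref{lem:free}~iii), the cone $\Fr(\Mt_d,x)$ is a linear image of $\Fr(X,\sigma(x))$. So the latter is not finitely generated, and $X$ is not a Mori dream space.
\end{proof}

\section{Weights without resonance}\label{sec:nonresonant}

In this section $P$ is any set with $m\geq4$ elements. We remove all resonances, at the cost of a larger value of $n$.

\subsection{Prescribed linear systems}

\begin{lem}\label{lem:nonres}
Every integer $n>2^m$ is the sum of a system of weights on $P$ without resonance.
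\end{lem}

\begin{proof}
Give to $m-1$ points the weights $3$ and $2,4,\dots,2^{m-2}$, whose sum is $2^{m-1}+1$. The last point has weight $n-2^{m-1}-1\geq2$. Represent each split by the part $J$ which does not contain the last point.

The number $w(J)$ determines $J$: its parity tells whether the weight $3$ occurs, and the rest is a binary expansion. The two largest values of $w(J)$ are $2^{m-1}+1$ and $2^{m-1}-1$. So for $J\neq J'$ we have $w(J)\neq w(J')$ and $w(J)+w(J')\leq2^m<n$. Hence $t(J)\neq t(J')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prescribed}]
Let $\iota$ be associated with the weights of Lemma~\ref{lem:nonres}. Write $L=\sum b_JD_J$ with integers $b_J$. As there is no resonance, there is a function $\ell$ with integer values such that $\ell(t(J))=b_J$ for every proper split $J$ and $\ell(t(\{p\}))=0$ for every $p\in P$. Then $L_\ell=L$.

Proposition~\ref{prop:break} gives a symmetric line bundle $B=\rho^*L+F$, with $F$ effective and disjoint from $\iota(\Mb_P)$. Every section $s$ of $kL$ is, up to a nonzero constant, the restriction of the product of $\rho^*s$ with an equation of $kF$.
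\end{proof}

\subsection{Base loci and section rings}
We need two results from the literature.
\begin{itemize}
\item Braun \cite[Theorem~1]{Bra26} proves that $\Mb_{0,7}$ contains infinitely many rigid prime divisors. Such a divisor $E$ satisfies $\Bs(E)=E$.
\item González and Karu \cite{GK16} construct projective toric surfaces, such as $\PP(7,15,26)$, whose blow-up at the identity of the torus carries a nef and big divisor which is not semiample.
\end{itemize}
The next lemma transfers the second example to $\Mb_{0,m}$. It follows the method of Castravet and Tevelev \cite{CT15}. We give the proof because we need a statement about a single divisor.

\begin{lem}\label{lem:toric}
For some $m$, there is a line bundle on $\Mb_{0,m}$ whose section ring is not finitely generated.
\end{lem}

\begin{proof}
The section ring $R=\bigoplus_kR_k$ of a nef and big divisor which is not semiample is not finitely generated \cite[Theorem~2.3.15]{Laz04}. Apply this to a sufficiently divisible multiple of the divisor of González and Karu. Then there are a lattice polygon $\Delta$ and an integer $\mu\geq0$ with the following property. The space $R_k$ consists of the Laurent polynomials in two variables with exponents in $k\Delta$ and multiplicity at least $k\mu$ at $(1,1)$.

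Form a list $u_1,\dots,u_N\in\ZZ^2$ from the primitive inner normals of $\Delta$ and many copies of each of $(\pm1,0)$ and $(0,\pm1)$. Choose the numbers of copies so that $\sum u_i=0$. For $J\subset\{1,\dots,N\}$, write $u_J=\sum_{i\in J}u_i$. If there are enough copies, each normal of $\Delta$ is cancelled by a sum of distinct copies. These relations, together with those between opposite copies, span all linear relations among the $u_i$. So the space of relations is spanned by relations of the form $u_J=0$.

Take $P=\{0,\infty,1,\dots,N\}$ and let
$$L=-\mu\,D_{\{0,\infty\}}-\sum_J\Bigl(\min_{\nu\in\Delta}\langle\nu,u_J\rangle\Bigr)D_{\{0\}\cup J},$$
where $J$ runs over the nonempty proper subsets of $\{1,\dots,N\}$. The Kapranov morphism $(z_1:\dots:z_N)$ is proper and birational from the complement of the divisors $D_{\{0\}\cup J}$ onto the torus $T$ of $\PP^{N-1}$. A section of $kL$ is therefore a Laurent polynomial in the $z_i$, homogeneous of degree $0$. Its order along $D_{\{0,\infty\}}$ is its multiplicity at the identity of $T$. Its order along $D_{\{0\}\cup J}$ is the minimum of $\gamma_J=\sum_{i\in J}\gamma_i$ over its exponents $\gamma$.

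Let $\gamma$ be an exponent of a section of $kL$. If $u_J=0$, then also $u_{J^c}=0$. Thus $\gamma_J\geq0$ and $\gamma_{J^c}\geq0$, which forces $\gamma_J=0$. So $\gamma$ is orthogonal to all relations among the $u_i$, and $\gamma_i=\langle\nu,u_i\rangle$ for a unique $\nu\in\ZZ^2$. For exponents of this form, the conditions along the divisors $D_{\{0\}\cup J}$ are equivalent to $\nu\in k\Delta$, because the normals of $\Delta$ belong to the list.

The sections of $kL$ are thus pulled back by the homomorphism $T\to(\CC^*)^2$ defined by the $u_i$. This homomorphism is smooth and surjective, so it preserves multiplicities at the identity. Hence the section ring of $L$ is isomorphic to $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
For i), apply Theorem~\ref{thm:prescribed} with $m=7$. Each rigid prime divisor $E$ of $\Mb_{0,7}$ yields a symmetric class $B$ with $\iota^{-1}(\Bs(B))=E$. The embedding $\iota$ does not depend on $E$, so these stable base loci are pairwise distinct. By Lemma~\ref{lem:free}~ii), so are the corresponding ones in $\Mt_n$.

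For ii), take $m$ and $L$ as in Lemma~\ref{lem:toric}, and let $n>2^m$. Let $B=\rho^*L+F$ be as in the proof of Theorem~\ref{thm:prescribed}. A multiple of $B$ is effective. So after increasing $N$ in Proposition~\ref{prop:break}, we may assume that $B$ is big. The section ring $R(B)$ maps onto that of $L$, so it is not finitely generated.

Some multiple $eB$ is the pullback of a big line bundle $\widetilde B$ on $\Mt_n$, and $R(\widetilde B)=R(eB)^{\Sym_n}$. The domain $R(B)$ is integral over $R(\widetilde B)$, and the extension of fraction fields is finite. If $R(\widetilde B)$ were finitely generated, the finiteness of integral closure would make $R(B)$ finitely generated as well. So $R(\widetilde B)$ is not finitely generated.
\end{proof}

\end{document}
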